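# The Minkowski content of metric spheres in $\gamma$-Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The boundary of a fixed metric ball in $\gamma$-Liouville quantum gravity ($\gamma$-LQG) has Euclidean Hausdorff dimension $\Delta=2-\xi Q+\xi^2/2$. We show that for every $\gamma\in(0,2)$, almost surely, the boundary of *every* metric ball has a positive and finite $\Delta$-dimensional Minkowski content. The content measures are continuous in the centre and the radius, and their integral over the radius is a deterministic multiple of the Gaussian multiplicative chaos with parameter $\xi$. We also construct the intrinsic surface measure on every metric sphere. In particular, the LQG volume of every ball is continuously differentiable in its radius, with positive derivative.

## 1. Introduction

Liouville quantum gravity is a family of random planar geometries indexed by $\gamma\in(0,2)$. Each has an area measure [DS11] and a metric [DDDF20, GM21], and the case $\gamma=\sqrt{8/3}$ is equivalent to Brownian geometry [MS20]. In that case, the sphere of radius $s$ around a typical point has a well-defined size, namely the derivative in $s$ of the volume of the ball. This size is a local time of tree-indexed Brownian motion, and it has been studied through that description [BMJ06, LeG24]. No such description is available for other values of $\gamma$.

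For general $\gamma$, the known results on spheres concern exponents. Let $d_\gamma>2$ be the dimension of $\gamma$-LQG, and set
$$\xi=\gamma/d_\gamma,\qquad Q=\gamma/2+2/\gamma,\qquad \Delta=2-\xi Q+\xi^2/2 .$$
By the work of Gwynne [Gwy20] and of Gwynne, Pfeffer and Sheffield [GPS22], a sphere with fixed centre and radius a.s. has Hausdorff dimension $\Delta$ in the Euclidean metric and $d_\gamma-1$ in the LQG metric. Small balls have volume $s^{d_\gamma+o(1)}$ [AFS20], and dimension bounds for other sets defined by the metric appear in [BGH26]. Gwynne and Sung [GS22] identified the Minkowski content of the whole surface with the area measure, but this measure gives a fixed sphere no mass.

In this paper, we solve the problem of constructing the natural measures on metric spheres. The Euclidean version is the analogue of the Lawler–Rezaei theorem on the Minkowski content of SLE [LR15], and to our knowledge it was open for every $\gamma$. The intrinsic version was open for $\gamma\ne\sqrt{8/3}$. We obtain both for all centres and radii simultaneously.

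### 1.1. The metric and the chaos measures

Let $h$ be a whole-plane Gaussian free field (GFF) with circle averages $h_t(z)$, normalized by $h_1(0)=0$. Let $D=D_h$ be its $\gamma$-LQG metric. We write
$$\mathcal B_s(x)=\{y:D(x,y)<s\},\qquad \mathcal S_s(x)=\{y:D(x,y)=s\}=\partial\mathcal B_s(x).$$
For $\alpha\in(0,2)$, the chaos measure $\mu^\alpha$ is the a.s. vague limit of $t^{\alpha^2/2}e^{\alpha h_t(z)}dz$ as $t\to0$ along powers of $2$ [DS11]. It has full support and no atoms, and $\mu^\gamma$ is the LQG area measure.

### 1.2. The main result

**Theorem 1.** *Fix $\gamma\in(0,2)$ and $\alpha\in[\xi,\gamma]$. There is a constant $\kappa_\alpha\in(0,\infty)$ for which the following holds almost surely. There are finite measures $\ell^\alpha_{x,s}$, weakly continuous in $(x,s)\in\mathbb C\times(0,\infty)$, such that:*

1. *For every $x$, we have $\mu^\alpha=\int_0^\infty\ell^\alpha_{x,s}\,ds$.*
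2. *For every $(x,s)$, the support of $\ell^\alpha_{x,s}$ is $\partial\{y:D(x,y)\le s\}$. In particular, $\ell^\alpha_{x,s}$ is a nonzero measure on $\mathcal S_s(x)$.*
3. *As $\varepsilon\to0$ with $1/\varepsilon\in\mathbb N$, we have the weak convergence*
$$\varepsilon^{\alpha^2/2-\xi Q}e^{(\alpha-\xi)h_\varepsilon(z)}\,\mathbf 1\{\operatorname{dist}(z,\mathcal S_s(x))\le\varepsilon\}\,dz\ \longrightarrow\ \kappa_\alpha\ell^\alpha_{x,s},$$
*locally uniformly in $(x,s)$. Here $\operatorname{dist}$ is the Euclidean distance.*

The constant $\kappa_\alpha$ is the mean oscillation of a Busemann function; see (4). The two endpoint values of $\alpha$ are the most important ones.

**Corollary 2.** *Almost surely, for every $x\in\mathbb C$ and $s>0$, the Minkowski content*
$$\lim_{\varepsilon\to0}\varepsilon^{\Delta-2}\operatorname{Area}\{z:\operatorname{dist}(z,\mathcal S_s(x))\le\varepsilon\}$$
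*exists in $(0,\infty)$. It is continuous in $(x,s)$, and the associated content measures integrate over $s$ to $\kappa_\xi\mu^\xi$.*

*Proof.* For $\alpha=\xi$, the weight in Theorem 1(3) is $\varepsilon^{\Delta-2}$. Neighbourhoods increase with $\varepsilon$, so the restriction $1/\varepsilon\in\mathbb N$ can be dropped. ∎

**Corollary 3.** *Almost surely, for every $x$ and $s>0$, the measures $\varepsilon^{-1}\mu^\gamma|_{\mathcal B_{s+\varepsilon}(x)\setminus\mathcal B_s(x)}$ converge weakly to $\ell^\gamma_{x,s}$. For every $x$, the function $s\mapsto\mu^\gamma(\mathcal B_s(x))$ is $C^1$ on $(0,\infty)$, with strictly positive derivative.*

*Proof.* By Theorem 1, these measures equal $\varepsilon^{-1}\int_s^{s+\varepsilon}\ell^\gamma_{x,t}\,dt$, and the integrand is continuous and nonzero. ∎

Our measures live on the whole sphere. We do not construct a length for the outer boundary of a ball, which is a smaller set.

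The starting point is an idea of Bhatia [Bha23]. Confluence of geodesics makes a small increment of a distance profile a local function of the field, and Weyl scaling gives its size. Sums of powers of such increments therefore converge to chaos measures, as he proved along the boundary of a half-plane. The link to spheres is the identity
$$\int_0^\infty\mathbf 1\{\operatorname{dist}(z,\mathcal S_s(x))\le\varepsilon\}\,ds=\operatorname*{osc}_{\overline B_\varepsilon(z)}D(x,\cdot).$$
Thus the Minkowski content, integrated over the radius, is a planar $1$-variation of the distance profile. Our task is to remove the integral. This requires error bounds, so we compute conditional means where [Bha23] uses an axiomatic characterization of chaos.

Several other tools are borrowed. Comparing consecutive scales follows [LR15]. Perturbing distances by a bump function is a standard device; see [MQ20, Gwy20]. The decoupling of points on one sphere is related to the two-point estimate of [Gwy20]. The moment computation in Section 4 is a form of Stein's method for concentration; see [Cha07].

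**Notational comments.** We write $d=d_\gamma$ and $\mu=\mu^\alpha$. The open Euclidean disc is $B_t(z)$, and $\mathbb A_{t,t'}(z)=\{y:t\le|y-z|\le t'\}$. The internal metric of an open set $U$ is $D(\cdot,\cdot;U)$. Constants $c,C>0$ may change from line to line.

## 2. Outline of the argument

**Section 4: Concentration along a sphere.** If a small disc lies at distance nearly $s$ from $x$, a path of length $s$ cannot go far after visiting it. Resampling the field in the disc therefore changes $\mathcal S_s(x)$ only nearby. We deduce that an integral of local observables along the sphere is close to the integral of their conditional means. The failure probability is superpolynomially small, which later allows a union bound over centres and radii.

**Section 5: The one-point estimate.** We estimate the conditional probability that the sphere meets $\overline B_\varepsilon(z)$, given the field outside a larger disc. By confluence, the oscillation of the distance profile on $\overline B_\varepsilon(z)$ is local. A second use of confluence shows that the distance to $\overline B_\varepsilon(z)$ has a Lipschitz conditional density. The resulting normalized estimate does not depend on $\varepsilon$.

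**Section 6: Convergence of the prelimiting measures.** The two estimates give a subpolynomial upper bound by induction on scales. They then show that the approximations are uniformly Cauchy.

**Section 7: Positivity at every radius.** We find many discs which each have a reasonable conditional chance of charging a given sphere. By Section 4, one of them does. Section 8 completes the proof.

## 3. Preliminaries

### 3.1. The setting

Until Section 8, we fix disjoint closed discs $K,K'\subset B_{1/2}(0)$ and consider $x\in K'$, $z\in K$ and $s\in\mathbb R$. Put
$$u=D(x,\cdot),\qquad u_t(z)=\min_{\overline B_t(z)}u,\qquad \sigma_t(z)=t^{\xi Q}e^{\xi h_t(z)},\qquad w_t(z)=t^{\alpha^2/2}e^{\alpha h_t(z)} .$$
Let $\operatorname{diam}_t(z)$ be the diameter of $\overline B_t(z)$ for $D(\cdot,\cdot;B_{3t/2}(z))$. We often omit the argument $z$. The $\sigma$-algebra $\mathcal F_{z,t}$ is generated by the field outside $B_t(z)$. Our small parameter is $r$, and $\mathbb E_z,\mathbb P_z$ denote conditioning on $\mathcal F_{z,r}$.

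An event is *overwhelming* if its complement has probability $O(r^p)$ for every $p$. Following [EKY13], we write $X\prec Y$ if $\{|X|\le r^{-\zeta}Y+r^p\}$ is overwhelming for all $\zeta,p>0$. Such bounds are uniform in $x,z,s$ and in the scales involved.

Suppose that $X\prec Y$ and $\|X\|_{L^{1+c}}\le r^{-C}$. By Hölder's and Markov's inequalities, the relation is then preserved under conditional expectation and under integration over $z\in K$. The moment condition holds whenever we use this rule, by Gaussianity of circle averages and Proposition 4(1).

### 3.2. The LQG metric

The metric $D$ is geodesic, induces the Euclidean topology, and has compact closed balls. We use the following axioms [GM21].

- *Locality.* For deterministic open $U$, the metric $D(\cdot,\cdot;U)$ is determined by $h|_U$.
- *Weyl scaling.* Almost surely, for every continuous $\phi$, the $D_{h+\phi}$-length of a path is the integral of $e^{\xi\phi}$ against its $D_h$-length.
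- *Scaling.* For fixed $z,t$, the metric $\sigma_t(z)^{-1}D(z+t\,\cdot,z+t\,\cdot)$ is the LQG metric of $h(z+t\,\cdot)-h_t(z)$. This field has the law of $h$.

**Proposition 4** (known results).

1. *[DFGPS20, Theorems 1.8, 1.9] Let $U$ be open and connected. The $D(\cdot,\cdot;U)$-distance between two disjoint nontrivial continua in $U$ has finite moments of all real orders. The $D(\cdot,\cdot;U)$-diameter of such a continuum has finite moments of all orders below $4d/\gamma^2$.*
2. *[DFGPS20, Theorem 1.7, Proposition 3.18] On compact sets, $D$ is Hölder continuous with respect to the Euclidean metric. The exponent is deterministic and the constant has a polynomial tail.*
3. *[AFS20, Theorem 1.1 and Section 5.1] For all $\zeta,p>0$, uniformly over $y$ in a compact set, $t^{d+\zeta}\le\mu^\gamma(\mathcal B_t(y))\le t^{d-\zeta}$ with probability $1-O(t^p)$.*
4. *[GPS22, Theorem 1.2] Almost surely, for every neighbourhood $U$ of $0$, there are a neighbourhood $U'\subset U$ of $0$ and a point of $U\setminus U'$ which lies on every geodesic from $U'$ to $\mathbb C\setminus U$.*

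Almost surely, $\sup_{z\in K}|h_t(z)|\le(2+o(1))\log(1/t)$ as $t\to0$ [HMP10]. Moreover $Q>2$, and
$$2+\tfrac{\alpha^2}2-\xi Q-2(\alpha-\xi)=\tfrac{(2-\alpha)^2}2-\xi(Q-2)\ge(\gamma-\xi)(Q-2)>0 .$$
We can therefore fix $a\in(0,1)$ and $A>1$ such that, almost surely, for all small $t$ and all $z\in K$,
$$t^A\le\sigma_t(z)\le t^{2a},\qquad t^2w_t(z)/\sigma_t(z)\le t^a, \tag{1}$$
$$D(y,y')\le t^{2a}\quad\text{for all }y,y'\in B_1(0)\text{ with }|y-y'|\le2t. \tag{2}$$
Call $z$ *tame* if (1) holds for $t=r$ and $|s-u_r(z)|\le r^a$. This event belongs to $\mathcal F_{z,r}$.

**Lemma 5.** *For each $\zeta>0$, the following hold on an overwhelming event, for all $z\in K$ and $t\in[r^2,4r]$.*

1. *If $|z-z'|\le t$ and $t'\in[t/2,2t]$, then $r^\zeta\le\sigma_{t'}(z')/\sigma_t(z)\le r^{-\zeta}$.*
2. *There are a loop around $\mathbb A_{2t,3t}(z)$ and a path across $\mathbb A_{t/2,3t}(z)$, each of length at most $r^{-\zeta}\sigma_t(z)$.*
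3. *The distance across $\mathbb A_{t,4t/3}(z)$ is at least $r^\zeta\sigma_t(z)$.*
4. *If $r^{A+1}\le\delta_1\le\delta_2\le r^{a/2}$, every $\delta_1$-separated subset of $(B_1(0),D)$ of diameter at most $\delta_2$ has at most $r^{-\zeta}(\delta_2/\delta_1)^d$ points.*

*Proof.* For (1)–(3), take a net of polynomially many pairs $(z,t)$ whose mesh is a small multiple of $t$. At each net point, apply scaling together with the Borell–TIS inequality for (1), and Proposition 4(1), in slightly adjusted annuli, for (2) and (3). The loop is formed from finitely many overlapping crossings. A union bound finishes these cases.

For (4), fix $p$. By Proposition 4(2), a deterministic grid of polynomial size is $r^{A+2}$-dense for $D$ with probability $1-O(r^p)$. Apply Proposition 4(3) at the grid points and at dyadic radii, and compare volumes. ∎

If $|z-z'|\le t$, a geodesic from $x$ to $\overline B_t(z')$ meets the loop in (2). Hence, on the same event,
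$$u_{t/2}(z)\le u_t(z')+2r^{-\zeta}\sigma_t(z). \tag{3}$$

### 3.3. The field inside a disc

**Lemma 6.** *Fix $\tau>0$, and let $\rho\in[r^2,r]$.*

1. *View $h|_{B_{2r^\tau\rho}(z)}$ modulo constants. The total variation distance between its conditional law given $\mathcal F_{z,\rho}$ and its unconditional law is $\prec r^\tau$.*
2. *For $t\le\rho/2$, we have $\mathbb E[(\operatorname{diam}_t/\sigma_t)^d\mid\mathcal F_{z,\rho}]\prec1$.*

*Proof.* On $B_\rho(z)$, write $h=\mathring h+\mathfrak h$, where $\mathfrak h$ is harmonic and $\mathcal F_{z,\rho}$-measurable, and $\mathring h$ is an independent zero-boundary GFF. The oscillation $V$ of $\mathfrak h$ on $B_{3\rho/4}(z)$ has a Gaussian tail, and its law does not depend on $z,\rho$.

Cut off $\mathfrak h-\mathfrak h(z)$ smoothly at scale $r^\tau\rho$. By the gradient estimate for harmonic functions, the result has Dirichlet norm at most $CVr^\tau$. By the Cameron–Martin theorem, the conditional law in (1) is within $CVr^\tau$ of the corresponding law for $\mathring h$. Averaging gives the same comparison for the unconditional law, and (1) follows.

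By Weyl scaling, $\operatorname{diam}_t/\sigma_t$ is within a factor $e^{\xi V}$ of the same ratio for $\mathring h$. The ratio for $h$ has a bounded $d$-th moment, since $d<4d/\gamma^2$. Restricting to $\{V\le C\}$ shows that the ratio for $\mathring h$ does too. This proves (2). ∎

### 3.4. Confluence and Busemann functions

Call a closed annulus a *bottleneck* if it contains a point $\mathsf z$ with the following property. Every path in the annulus joining its two boundary circles can be replaced by a path in the annulus which has the same endpoints, is no longer, and visits $\mathsf z$. This event, and a choice of $\mathsf z$, are determined by the field modulo constants in any neighbourhood of the annulus. A larger concentric annulus is then a bottleneck as well.

**Lemma 7.**

1. *Suppose that $\mathbb A_{t,t'}(z)$ is a bottleneck, $x\notin B_{t'}(z)$ and $y\in\overline B_t(z)$. Then*
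$$D(x,y)=D^{\rm out}(x,\mathsf z)+D^{\rm in}(\mathsf z,y),$$
*where $D^{\rm out}$ uses only paths avoiding $B_t(z)$, and $D^{\rm in}$ uses only paths in $\overline B_{t'}(z)$.*
2. *There is $\chi>0$ such that, for each of the fields $h$ and $h-\alpha\log|\cdot|$, the annulus $\mathbb A_{t,t'}(0)$ is a bottleneck with probability at least $1-C(t/t')^\chi$.*

*Proof.* In (1), the inequality $\le$ is clear. For the converse, take a path from $x$ to $y$. Its first and last inward crossings of the annulus either coincide or occupy disjoint time intervals. Reroute them through $\mathsf z$, and in the second case delete the part between the two visits to $\mathsf z$. This gives paths of the two required kinds without increasing the total length.

For (2), apply Proposition 4(4) to $B_1(0)$. We obtain $\eta>0$ such that all geodesics from $\partial B_\eta(0)$ to $\partial B_1(0)$ share a point. Apply it again to $B_\eta(0)$. The same geodesics must avoid a neighbourhood of $0$, since otherwise they would visit the second confluence point twice. They also stay in a bounded set. So $\mathbb A_{1/M,M}(0)$ is a bottleneck for a random $M$, and hence with positive probability for some fixed $M$.

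By absolute continuity, this probability is also positive for $h-\alpha\log|\cdot|$. For both fields, it is unchanged when the annulus is dilated. We now use [GM20, Lemma 3.1]: among $k$ events of uniformly positive probability, determined by the GFF modulo constants in geometrically separated concentric annuli, at least one occurs with probability $1-Ce^{-ck}$. This gives (2). ∎

Let $\mathsf h=h-\alpha\log(|\cdot|\vee1)$. By Lemma 7, the Busemann function $\mathfrak B(y,y')=\lim_{x\to\infty}(D_{\mathsf h}(x,y)-D_{\mathsf h}(x,y'))$ exists on $\overline B_1(0)^2$. Define
$$\kappa_\alpha=\mathbb E\Big[\max_{y,y'\in\overline B_1(0)}\mathfrak B(y,y')\Big]. \tag{4}$$
The maximum lies between $D_{\mathsf h}(0,\partial B_1(0))$ and the diameter of $\overline B_1(0)$. Thus $\kappa_\alpha\in(0,\infty)$.

### 3.5. Perturbing the field in an annulus

Fix a smooth $[0,1]$-valued function which is supported in the interior of $\mathbb A_{1/4,1}(0)$ and equals $1$ on $\mathbb A_{1/2,2/3}(0)$. Let $\phi_t$ be its copy centred at $z$ and dilated by $t$. Orthogonal projection gives $h=h^\perp+\lambda\phi_t$, where $\lambda$ is independent of $h^\perp$ and is a centred Gaussian of fixed variance.

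Let $\Theta_t$ be the $D_{h^\perp}$-distance across $\mathbb A_{t/2,2t/3}(z)$. It is $e^{-\xi\lambda}$ times the corresponding $D$-distance, so both $\Theta_t/\sigma_t$ and $\sigma_t/\Theta_t$ have bounded moments of all orders.

**Lemma 8.** *Let $U<\infty$ be the infimum of the $D$-lengths of an $h^\perp$-measurable family of paths, all of which cross $\mathbb A_{t/2,2t/3}(z)$. Given $h^\perp$, the variable $U$ has a density whose supremum and total variation are at most $C/\Theta_t$.*

*Proof.* Put $v=e^{\xi\lambda}$. The length of a path is the integral of $v^{\phi_t}$ against its $D_{h^\perp}$-length. This is concave in $v$, with slope at least $\Theta_t$, and the infimum $U(v)$ inherits both properties. The inverse function $V$ thus has a nondecreasing derivative, bounded by $1/\Theta_t$. The density of $U$ is $(\mathsf q\circ V)V'$, where $\mathsf q$ is the density of $v$. Since $\mathsf q$ is bounded and unimodal, the claim follows. ∎

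## 4. Concentration along a sphere

Fix $\theta\in(0,a/2]$ and put $\Lambda=r^{-\theta}$. A jointly measurable family $(X_z)_{z\in K}$ with values in $[0,1]$ is an *observable at level $s$* if:

- $X_z$ is a function of the restrictions to $B_r(z)$ of $h$ and of $u\wedge(s+\Lambda\sigma_r(z))$;
- $X_z=0$ unless $z$ is tame and some $y\in\overline B_{r/2}(z)$ satisfies $|u(y)-s|\le\Lambda\sigma_r(z)$.

**Proposition 9.** *Let $b=r^2\Lambda^{2d}$. Uniformly over observables at level $s$,*
$$\int_K(X_z-\mathbb E_zX_z)\,dz\ \prec\ b+\Big(b\int_K\mathbb E_zX_z\,dz\Big)^{1/2}.$$

To prove this, we divide the tame points into $O(\log^2(1/r))$ classes. A class is indexed by a dyadic $\delta$ and by $\varrho=2^j\Lambda^2\delta\le2r^a$, with $j\ge0$. It consists of the tame $z$ for which $\sigma_r(z)\in[\delta,2\delta)$ and
$$|s-u_r(z)|\le\varrho\quad(j=0),\qquad\qquad \varrho/2<s-u_r(z)\le\varrho\quad(j\ge1).$$
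Outside these classes, $X_z$ vanishes. Fix a class, and let $I_z$ be its indicator, which is $\mathcal F_{z,r}$-measurable. Say that $z'$ is *near* $z$ if $D(\overline B_r(z),\overline B_r(z'))\le3\varrho$, and *far* from $z$ otherwise.

**Lemma 10.** *The variables $I_{z'}X_{z'}$ and $I_{z'}\mathbb E_{z'}X_{z'}$ become $\mathcal F_{z,r}$-measurable after multiplication by $I_z\mathbf 1\{z'\text{ is far from }z\}$.*

*Proof.* We may assume that $B=\overline B_r(z)$ and $B'=\overline B_r(z')$ are disjoint. Let $\mathcal F$ be generated by the field outside both discs. By locality, $D(B,B')$ and $D(x,B\cup B')$ are $\mathcal F$-measurable.

If $I_z=1$ and $z'$ is far from $z$, every path from $x$ to $B'$ through $B$ is longer than $s+2\varrho$. So $u\wedge(s+2\varrho)$ on $B'$ can be computed from paths avoiding $B$. Together with the field in $B'$, this function determines $I_{z'}$ and $I_{z'}X_{z'}$. This proves the first claim, and also the same claim for $I_{z'}$ itself.

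If moreover $I_{z'}=1$, then the event
$$E=\{D(x,B\cup B')\ge s-\varrho,\ D(B,B')>3\varrho\}\in\mathcal F$$
occurs. By the same reasoning, $\mathbf 1_EI_{z'}X_{z'}$ is $\mathcal F_{z,r}$-measurable. The fields in the two discs are conditionally independent given $\mathcal F$. Hence $\mathbf 1_EI_{z'}\mathbb E_{z'}X_{z'}=\mathbb E_{z'}[\mathbf 1_EI_{z'}X_{z'}]$ is $\mathcal F$-measurable, which proves the second claim. ∎

**Lemma 11.** *We have $I_z\int_{\{z'\text{ near }z\}}I_{z'}(X_{z'}+\mathbb E_{z'}X_{z'})\,dz'\prec b$.*

*Proof.* Work on the event of Lemma 5 with $\zeta$ much smaller than $\theta$. Let $\Gamma_{z'}$ be the loop around $\mathbb A_{2r,3r}(z')$ which it provides. We may ignore $z'\in B_{10r}(z)$.

Consider a $10r$-separated set of points $z'$ of the class which are near $z$. A path from $\overline B_r(z)$ to $\overline B_r(z')$ meets $\Gamma_z$ and $\Gamma_{z'}$, so all these loops lie in a set of $D$-diameter at most $C\varrho$. By Lemma 5(1),(3), distinct loops are at distance at least $r^{C\zeta}\delta$. Lemma 5(4) then gives
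$$I_z\operatorname{Area}\{z'\text{ near }z:I_{z'}=1\}\prec r^2(\varrho/\delta)^d. \tag{5}$$
This proves the lemma for $j=0$.

Let $j\ge1$, and suppose that $I_{z'}X_{z'}\ne0$. Some point of $\overline B_{r/2}(z')$ has $u\ge s-2\Lambda\delta$, whereas $u\le s-\varrho/2+2r^{-\zeta}\delta$ on $\Gamma_{z'}$. Therefore $\Gamma_{z'}$ surrounds a point at distance exactly $\varrho/4$ from it. For $10r$-separated $z'$ near $z$, these points are $\varrho/4$-separated and form a set of diameter at most $C\varrho$. By Lemma 5(4), their number is $\prec1$. So the terms $X_{z'}$ contribute $\prec r^2$.

Finally, $I_{z'}X_{z'}\ne0$ implies $u_{r/2}(z')-u_r(z')+\operatorname{diam}_{r/2}(z')\ge\varrho/4$. By (3), Lemma 6(2) and Markov's inequality, $I_{z'}\mathbb E_{z'}X_{z'}\prec(\delta/\varrho)^d$. In view of (5), these terms also contribute $\prec r^2$. ∎

*Proof of Proposition 9.* Fix a class, a number $\zeta>0$ and an even integer $k\ge2$. Put $b'=r^{-\zeta}b$ and
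$$Y_z=\frac{I_z(X_z-\mathbb E_zX_z)}{b'},\qquad S=\int_KY_z\,dz,\qquad U=2+\int_K\frac{I_z(X_z+\mathbb E_zX_z)}{b'}\,dz .$$
Define $S_z,U_z$ in the same way, integrating only over points far from $z$. Let $G(S,U)=S^{k-1}U^{-k/2}$ and $R=S/\sqrt U$. Lemma 10 gives $\mathbb E[Y_zG(S_z,U_z)]=0$, so
$$\mathbb ER^k=\int_K\mathbb E\big[Y_z\big(G(S,U)-G(S_z,U_z)\big)\big]\,dz .$$

By Lemma 11, on an overwhelming event, $I_z=1$ implies $|S-S_z|\le1$ and $|U-U_z|\le1$. Each point $(S',U')$ on the segment between $(S,U)$ and $(S_z,U_z)$ then satisfies $|S'|\le U'$, $|S'|\le|S|+1$ and $U'\ge U/2$. Both partial derivatives of $G$ are thus bounded on this segment by $C_k(|R|+1)^{k-2}/U$.

All these variables are bounded by a power of $1/r$, so the exceptional event contributes $o(1)$. Since $\int_K|Y_z|\,dz\le U$, we obtain
$$\mathbb ER^k\le C_k\,\mathbb E(|R|+1)^{k-2}+o(1).$$
Hence $\mathbb ER^k$ is bounded as $r\to0$.

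Since $k$ and $\zeta$ are arbitrary, summing over the classes gives $T\prec b+(b(2N+|T|))^{1/2}$, where $T=\int_K(X_z-\mathbb E_zX_z)\,dz$ and $N=\int_K\mathbb E_zX_z\,dz$. Solving for $|T|$ completes the proof. ∎

## 5. The one-point estimate

Fix $\beta\in(0,1)$, and let $\varepsilon\in[r^{1+\beta},r^{1+\beta/2}]$. We treat two choices of a variable $\Omega$ and a constant $\kappa_\Omega$ together:
$$\Omega=\sigma_\varepsilon^{-1}\operatorname*{osc}_{\overline B_\varepsilon(z)}u,\quad\kappa_\Omega=\kappa_\alpha;\qquad\text{or}\qquad\Omega=1,\quad\kappa_\Omega=1 .$$
For $\eta\in\{-r,0,r\}$, set
$$O_z=\sigma_\varepsilon^{-1}\mathbf 1\{u_\varepsilon-\eta\sigma_\varepsilon\le s\le u_\varepsilon+(\Omega+\eta)\sigma_\varepsilon\}.$$
With the first choice and $\eta=0$, the function $w_\varepsilon O_z$ is the density in Theorem 1(3). The second choice will identify the limit. The parameter $\eta$ will absorb small changes in $(x,s)$.

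**Proposition 12.** *There are $c>0$ and random variables $\Psi_z$, which depend on $x,s,r$ but not on $\varepsilon,\Omega,\eta$, such that*
$$\mathbb E_z[w_\varepsilon O_z]\prec\frac{w_r}{\sigma_r+|s-u_r|},\qquad \mathbb E_z[w_\varepsilon O_z]-\kappa_\Omega\Psi_z\prec\frac{r^c\,w_r}{\sigma_r+|s-u_r|}.$$

Let $\mathbb P^*=(w_\varepsilon/w_r)\,\mathbb P$, so that $\mathbb E_z[w_\varepsilon O_z]=w_r\mathbb E_z^*O_z$. The two measures have the same overwhelming events. By the Cameron–Martin theorem, passing to $\mathbb P^*$ adds the deterministic function $\alpha\log_+\big(r/(|\cdot-z|\vee\varepsilon)\big)$ to $h$. We record three consequences.

First, under $\mathbb P^*$, the field $h(z+\varepsilon\,\cdot)-h_\varepsilon(z)$ on $B_{r/\varepsilon}(0)$ has the law of $\mathsf h$.

Second, Lemma 6(1) holds under $\mathbb P^*$, as does Lemma 6(2) with $t=\varepsilon$. Put $\widehat\Omega=2+\operatorname{diam}_\varepsilon/\sigma_\varepsilon$, so that $\Omega+|\eta|\le\widehat\Omega$. Then
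$$\mathbb E^*[\widehat\Omega^2\mid\mathcal F_{z,\rho}]\prec1\qquad(2\varepsilon\le\rho\le r). \tag{6}$$

Third, for $t\in[\varepsilon,r]$, the process $\xi^{-1}\log(\sigma_t/\sigma_r)$ is a Brownian motion with drift $-(Q-\alpha)$ in the time $\log(r/t)$, independent of $\mathcal F_{z,r}$. With $q=\min\{1/2,(Q-\alpha)/(4\xi)\}$, we get $\mathbb E^*_z(\sigma_t/\sigma_{t'})^{4q}\le(t/t')^{c}$ for $\varepsilon\le t\le t'\le r$. Hölder's inequality and (6) then give
$$\mathbb E_z^*\big[\widehat\Omega^{1+q}(\sigma_t/\sigma_{t'})^q\big]\prec(t/t')^{c}. \tag{7}$$

The added function is harmonic on the support of $\phi_t$ for $8\varepsilon\le t\le r/2$. So Lemma 8 also applies under $\mathbb P^*$ at these scales, and $\sigma_\varepsilon$, $\widehat\Omega$ and $\mathcal F_{z,r}$ are determined by $h^\perp$.

*Proof of Proposition 12.*

**Step 1: Upper bounds.** If $O_z\ne0$, then $|s-u_\varepsilon|\le\sigma_\varepsilon\widehat\Omega$. Applying Lemma 8 to $u_\varepsilon$ at a scale $t\in[8\varepsilon,r/2]$ gives
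$$\mathbb E^*[O_z\mid h^\perp]\le C\widehat\Omega/\Theta_t. \tag{8}$$
Take $t=r/2$ and use (6). For every event $E$ determined by the field in $B_{r/8}(z)$, we obtain
$$\mathbb E^*_z[O_z\mathbf 1_E]\prec\sigma_r^{-1}\,\mathbb P_z^*(E)^{1/2}. \tag{9}$$

Now put $Y=|s-u_r|$ and suppose that $Y\ge\sigma_r$. By (3), $u_\varepsilon-u_r\prec\max_t\Theta_t$, the maximum being over dyadic $t\in[8\varepsilon,r/2]$. So, for each $\zeta>0$, on an overwhelming event, $O_z\neq0$ forces either $\sigma_\varepsilon\widehat\Omega\ge Y/2$, or $\Theta_t\ge r^\zeta Y$ for some such $t$.

In the first case, $O_z\le(2/Y)^{1+q}\widehat\Omega^{1+q}\sigma_\varepsilon^q$. In the second, the right side of (8) is at most $C(r^\zeta Y)^{-1-q}\widehat\Omega\,\Theta_t^q$. Summing over $t$ and using (7), we find
$$\mathbb E_z^*O_z\prec\sigma_r^q\,Y^{-1-q}. \tag{10}$$
Together with (9), this proves the first assertion.

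**Step 2: Two bottlenecks.** Let $0<\tau<\tau'<\beta/8$ be constants to be chosen, and put
$$\rho_1=r^{1+\tau},\qquad\rho_2=r^{1+2\tau},\qquad\rho_3=r^{1+\beta/4},\qquad\rho_4=r^{1+3\beta/8}.$$
Until we choose them, the exponents $c,C$ do not depend on $\tau,\tau'$. Let $E_1$ and $E_2$ be the events that $\mathbb A_{\rho_2,\rho_1}(z)$ and $\mathbb A_{2\varepsilon,\rho_4}(z)$, respectively, are bottlenecks. By Lemmas 6(1) and 7(2) and by (9),
$$\mathbb E_z^*[O_z\mathbf 1_{(E_1\cap E_2)^c}]\prec r^{c\tau}/\sigma_r. \tag{11}$$

On $E_2$, Lemma 7(1) shows that the increments of $u$ on $\overline B_\varepsilon(z)$ are those of $D^{\rm in}(\mathsf z,\cdot)$. Hence $\Omega\mathbf 1_{E_2}$ is a function of $h|_{B_{2\rho_4}(z)}$ modulo constants. For the first choice of $\Omega$, it is distributed as the maximum in (4), multiplied by the indicator that $\mathbb A_{2,\rho_4/\varepsilon}(0)$ is a bottleneck for $\mathsf h$. For either choice, Lemmas 6(1) and 7(2), (6) and the Cauchy–Schwarz inequality give
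$$\mathbb E^*[\Omega\mathbf 1_{E_2}\mid\mathcal F_{z,\rho_3}]-\kappa_\Omega\prec r^{c\beta}. \tag{12}$$

**Step 3: A Lipschitz density.** Let $h^\perp$ now be the field with both its $\phi_{r/2}$ and $\phi_{\rho_2/2}$ components removed. Write $\Theta=\Theta_{r/2}$ and $\Theta'=\Theta_{\rho_2/2}$. The events $E_1,E_2$ and the variable $\Omega\mathbf 1_{E_2}$ are determined by $h^\perp$.

On $E_1$, Lemma 7(1) expresses $u_\varepsilon$ as a sum of two terms. Given $h^\perp$, each term depends on just one of the two removed coefficients, so the terms are conditionally independent. By Lemma 8, the density of the outer term has supremum and total variation at most $C/\Theta$, and the density of the inner term is at most $C/\Theta'$. Their convolution $\mathsf p$ therefore satisfies
$$\mathsf p\le C/\Theta,\qquad|\mathsf p(y)-\mathsf p(y')|\le C|y-y'|/(\Theta\Theta').$$

Let $\nu=r^{\tau'}\sigma_r$ and $\psi(y)=\nu^{-1}(1-|y|/\nu)_+$. On $E_1\cap E_2$, the conditional mean of $O_z$ is $\sigma_\varepsilon^{-1}$ times the integral of $\mathsf p$ over an interval of length $\sigma_\varepsilon(\Omega+2\eta)_+$ which lies within $\sigma_\varepsilon\widehat\Omega$ of $s$. Comparing both terms below with $\Omega\,\mathsf p(s)$, we get, on this event,
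$$\big|\mathbb E^*[O_z-\Omega\psi(u_\varepsilon-s)\mid h^\perp]\big|\le\frac C\Theta\Big(r+\widehat\Omega^{1+q}\Big(\frac{\sigma_\varepsilon}{\Theta'}\Big)^q+\widehat\Omega\,\frac{\nu}{\Theta'}\Big).$$
We have $\mathbb E_z^*(\sigma_r/\sigma_{\rho_2})^2\le r^{-C\tau}$. By (6) and (7), it follows that
$$\mathbb E_z^*\big[(O_z-\Omega\psi(u_\varepsilon-s))\mathbf 1_{E_1\cap E_2}\big]\prec(r^{c\beta}+r^{\tau'-C\tau})/\sigma_r. \tag{13}$$

**Step 4: Removing the dependence on $\varepsilon$.** Note that $|\psi(y)-\psi(y')|\le\nu^{-1-q}|y-y'|^q$. By (3), $(u_\varepsilon-u_{\rho_3})^q\prec\sum_t\sigma_t^q$, where the sum is over dyadic $t\in[\varepsilon,\rho_3]$. By (7), replacing $u_\varepsilon$ by $u_{\rho_3}$ in (13) costs $\prec r^{c\beta-2\tau'}/\sigma_r$.

The variable $\mathbf 1_{E_1}\psi(u_{\rho_3}-s)$ is $\mathcal F_{z,\rho_3}$-measurable and at most $1/\nu$. Put $\Phi_z=\mathbb E^*_z[\mathbf 1_{E_1}\psi(u_{\rho_3}-s)]$. Then (11), (12) and (13) give
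$$\mathbb E_z^*O_z-\kappa_\Omega\Phi_z\prec\big(r^{c\tau}+r^{\tau'-C\tau}+r^{c\beta-2\tau'}\big)/\sigma_r.$$
Choose first $\tau'$ and then $\tau$ so small that the right side is at most $3r^{2c_0}/\sigma_r$ for some $c_0>0$.

The density of $\mathbb P^*$ on $\mathcal F_{z,\rho_3}$ is $w_{\rho_3}/w_r$, so $\Phi_z$ does not depend on $\varepsilon,\Omega,\eta$. Set $\Psi_z=w_r\Phi_z\mathbf 1\{Y\le r^{-c_0}\sigma_r\}$. The second assertion follows from the last display when $Y\le r^{-c_0}\sigma_r$, and from (10) otherwise. ∎

## 6. Convergence of the prelimiting measures

From now on, $r$ and $\varepsilon$ are reciprocals of integers. Fix a Borel function $f:K\to[0,1]$. Let $M_\varepsilon(x,s)$ and $N_\varepsilon(x,s)$ denote $\int_Kf\,w_\varepsilon O_z\,dz$ with $\eta=0$, for the first and second choices of $\Omega$ respectively.

**Proposition 13.** *Almost surely, $N_\varepsilon$ converges uniformly on $K'\times\mathbb R$ to a bounded continuous function $\ell_{x,s}(f)$, and $M_\varepsilon$ converges uniformly to $\kappa_\alpha\ell_{x,s}(f)$. If $f$ is continuous on $\mathbb C$ and supported in $K$, then for every $x\in K'$, the push-forward of $f\mu$ under $D(x,\cdot)$ has density $s\mapsto\ell_{x,s}(f)$.*

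The errors will be measured by
$$Z_r=1+\sup_{x\in K',\,s\in\mathbb R}\int_K\frac{w_r(z)\,dz}{\sigma_r(z)+|s-u_r(z)|}.$$
By (2), we can fix $A'$ such that, almost surely, for all small $r$,
$$|x-x'|+|s-s'|\le2r^{A'}\quad\Longrightarrow\quad D(x,x')+|s-s'|\le r^{2A+1}. \tag{14}$$
Let $\mathcal N_r$ be a deterministic $r^{A'}$-net of $K'\times[-2/r,2/r]$, of polynomial size.

**Lemma 14.** *There are $\beta,c>0$ for which the following holds almost surely. For each $\zeta>0$, all small $r$, all $\varepsilon,\varepsilon'\in[r^{1+\beta},r^{1+\beta/2}]$, and all points of $K'\times\mathbb R$ with $|x-x'|+|s-s'|\le r^{A'}$,*
$$N_\varepsilon(x,s)\le r^{-\zeta}Z_r,\qquad|M_\varepsilon(x,s)-\kappa_\alpha N_{\varepsilon'}(x',s')|\le r^cZ_r .$$

*Proof.* Take $\theta=a/(4d+2)$ in Section 4. Let $H_z=\{|h_\varepsilon(z)-h_r(z)|\le\beta^{1/3}\log(1/r)\}$. The Gaussian tail bound gives $\mathbb P(H_z^c)\le2r^{\beta^{-1/3}/2}$. We fix $\beta$ so small that, for small $r$:

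- on $H_z$, we have $3\sigma_\varepsilon\le\Lambda\sigma_r$ and $w_\varepsilon/\sigma_\varepsilon\le\Lambda w_r/\sigma_r$;
- $\mathbb E[(w_\varepsilon/\sigma_\varepsilon)\mathbf 1_{H_z^c}]\le r^{10}$.

There are at most $r^{-2}$ values of $\varepsilon$. By Markov's inequality and Borel–Cantelli, inserting $\mathbf 1_{H_z}$ eventually changes the integrals of $w_\varepsilon O_z$ and of its conditional mean by at most $r$, uniformly in $x,s,\varepsilon$. By (1) and (2), eventually every $z$ with $O_z\ne0$ is tame.

The family
$$X_z=r^{2-a}\Lambda^{-1}f(z)\,w_\varepsilon O_z\,\mathbf 1_{H_z}\mathbf 1\{z\text{ is tame}\}$$
is an observable at level $s$, and $r^{a-2}\Lambda b=r^{a/2}$. Apply Propositions 9 and 12, take a union bound, and use Borel–Cantelli. Almost surely, for all small $r$, all points of $\mathcal N_r$ and all choices of $\varepsilon,\Omega,\eta$,
$$\int_Kfw_\varepsilon O_z\,dz\le r^{-\zeta}Z_r,\qquad\Big|\int_Kfw_\varepsilon O_z\,dz-\kappa_\Omega\int_{\{z\text{ tame}\}}f\Psi_z\,dz\Big|\le r^cZ_r. \tag{15}$$

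It remains to pass from the net to all points. If $|s|>2/r$, the quantities in the lemma vanish for small $r$. Otherwise, choose one net point within $2r^{A'}$ of both $(x,s)$ and $(x',s')$. Moving the centre changes $u$ by at most the $D$-distance moved, and $r^{2A+1}\le r\sigma_\varepsilon(z)$ by (1). By (14), each of $M_\varepsilon(x,s)$, $N_\varepsilon(x,s)$ and $N_{\varepsilon'}(x',s')$ lies between the corresponding integrals at the net point with $\eta=-r$ and $\eta=r$. Since $\Psi_z$ does not depend on $\varepsilon,\Omega,\eta$, the lemma follows from (15) after decreasing $c$. ∎

**Lemma 15.** *Almost surely, $Z_r\le r^{-o(1)}$ as $r\to0$.*

*Proof.* Take $f=1$, and let $N^*=\sup_{x,s}N_\varepsilon(x,s)$. For a dyadic $\delta$ and any $s'$, the set
$$\{z\in K:\sigma_\varepsilon\in[\delta,2\delta),\ u_\varepsilon\in[s'-\delta,s']\}$$
has $w_\varepsilon\,dz$-mass at most $2\delta N^*$. By (1), only $O(\log(1/\varepsilon))$ values of $\delta$ occur. For each of them, the range of $u_\varepsilon$ is covered by at most $\varepsilon^{-A-1}$ intervals of length $\delta$. Summing a harmonic series gives $Z_\varepsilon\le1+C\log^2(1/\varepsilon)N^*$.

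By Lemma 14, for each $\zeta>0$ we eventually have $Z_\varepsilon\le r^{-\zeta}Z_r$ whenever $\varepsilon\in[r^{1+\beta},r^{1+\beta/2}]$. Iterate this from $\varepsilon$ up to a fixed random scale. At each step, the logarithm of the inverse scale shrinks by a factor of at least $1+\beta/2$. Hence $Z_\varepsilon\le C\varepsilon^{-2\zeta/\beta}$ for a random $C$, and $\zeta$ is arbitrary. ∎

*Proof of Proposition 13.* Lemmas 14 and 15 give $\sup|M_\varepsilon-\kappa_\alpha N_{\varepsilon'}|\le\varepsilon^c$ for all small $\varepsilon$ and all $\varepsilon'\in[\varepsilon/2,2\varepsilon]$. Summing over dyadic blocks shows that both sequences converge uniformly, with limits in the ratio $\kappa_\alpha$. Taking $(x',s')\ne(x,s)$ in Lemma 14 shows that the limit is uniformly continuous.

For a continuous compactly supported function $g$ on $\mathbb R$, we have
$$\int g(s)N_\varepsilon(x,s)\,ds=\int_Kf(z)\Big(\frac1{\sigma_\varepsilon}\int_{u_\varepsilon}^{u_\varepsilon+\sigma_\varepsilon}g(s)\,ds\Big)w_\varepsilon(z)\,dz .$$
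The inner average converges uniformly to $g(u(z))$. If $f$ is continuous and supported in $K$, the right side therefore tends to $\int f\,g(u)\,d\mu$ along powers of $2$. ∎

## 7. Positivity at every radius

Say that a set $E$ *covers* an interval $J$ if the push-forward of $\mu|_E$ under $u$ dominates a positive multiple of Lebesgue measure on $J$.

**Proposition 16.** *Almost surely, for all $x\in K'$ and all $s\in(\min_Ku,\max_Ku)$, the disc $K$ covers a neighbourhood of $s$.*

By Lemma 7(2), we can fix $M>2$ such that $\mathbb A_{1/M,1/2}(0)$ is a bottleneck with positive probability. For a small $\zeta>0$, put $L=r^{-\zeta}$ and $\rho=r/L$. Call $z$ *primed* if it is tame, $B_r(z)\subset K$, and
$$L\sigma_r\le s-u_r\le L^3\sigma_r .$$
Let $X_z$ be the indicator that $z$ is primed, $\mathbb A_{\rho/M,\rho/2}(z)$ is a bottleneck, and $B_{\rho/M}(z)$ covers $[s-r^{A+1},s+r^{A+1}]$. This is an observable at level $s$ with $\Lambda=L$.

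**Lemma 17.** *There is a constant $C$ such that, for every sufficiently small $\zeta$, the event $\{\mathbb E_zX_z\ge L^{-C}\mathbf 1\{z\text{ is primed}\}\}$ is overwhelming.*

*Proof.* Let $E$ be the event that the above annulus is a bottleneck and that $B_{\rho/M}(z)$ covers some interval of length $c_1\sigma_\rho$. By Lemma 7(1), this event is determined by $h|_{B_\rho(z)}$ modulo constants. By scaling, its probability does not depend on $z$ or $\rho$. A nonzero continuous density is bounded below on some interval, so Proposition 13 shows that this probability is positive for small $c_1$. By Lemma 6(1), $\mathbb P_z(E)\ge c$ on an overwhelming event.

Define
$$\phi(y)=\min\Big\{1,\frac{\log_+(r/(2|y-z|))}{\log(L/2)}\Big\},$$
which equals $1$ on $B_\rho(z)$. Write $h=h^\perp+\lambda_0\phi$, where $\lambda_0=h_\rho(z)-h_{r/2}(z)$ has variance $\log(L/2)$ and is independent of $h^\perp$.

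We use (3), Lemmas 5 and 6(2), and the fact that $\log\sigma_t$ is a Brownian motion with negative drift in the time $\log(r/t)$. On an overwhelming event, they show that the following hold with $\mathbb P_z$-probability $1-o(1)$:

- $|\lambda_0|\le\log L$ and $\sigma_\rho\ge L^{-\xi Q-1}\sigma_r$;
- $u\le u_r+L^{1/2}\sigma_r$ on $B_{\rho/2}(z)$;
- the distance across $\mathbb A_{\rho/2,2\rho/3}(z)$ is at least $\sigma_\rho/L$.

It suffices to show that $\mathbb E[X_z\mid h^\perp]\ge L^{-C}$ whenever $z$ is primed, $E$ occurs, and these three properties hold.

Choose $y\in B_{\rho/M}(z)$ such that $u(y)$ is the midpoint of the covered interval, and let $U(\lambda)=D_{h^\perp+\lambda\phi}(x,y)$. Changing $\lambda$ adds a constant to the field on $B_\rho(z)$. So, for every $\lambda\ge\lambda_0$, the bottleneck persists, and the inner disc covers an interval with midpoint $U(\lambda)$ and length at least $c_1L^{-\xi Q-1}\sigma_r$.

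We have $U(\lambda_0)<s$ and $U(\lambda)\ge u_r+e^{\xi(\lambda-\lambda_0)}L^{-\xi Q-2}\sigma_r$. Hence $U(\lambda_*)=s$ for some $\lambda_*\in[\lambda_0,C\log L]$. For the field with $\lambda=\lambda_*$, the part of a geodesic from $x$ to $y$ after its first visit to $\overline B_r(z)$ has length at most $s-u_r$. Therefore
$$0\le U(\lambda_*+t)-s\le(e^{\xi t}-1)L^3\sigma_r\qquad(t\ge0).$$
Since $\sigma_r\ge r^A$ and $\zeta$ is small, $X_z=1$ for all $\lambda\in[\lambda_*,\lambda_*+L^{-\xi Q-5}]$. This interval has probability at least $L^{-C}$ under the centred Gaussian law of variance $\log(L/2)$. ∎

*Proof of Proposition 16.* Fix $\zeta$ so small that $(C+2d)\zeta<1/2$, with $C$ as in Lemma 17. By Borel–Cantelli, almost surely, Lemma 5 applies for all small $r$. So do Proposition 9 and the integrated form of Lemma 17, at every point of $\mathcal N_r$.

Take $(x,s)$ as in the statement, and let $(x',s')\in\mathcal N_r$ be a nearest net point. We use $(x',s')$ to define primed points and $X_z$. The continuous function
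$$F(z)=D(x',\overline B_r(z))+L^2\sigma_r(z)$$
converges uniformly on $K$ to $D(x,\cdot)$ as $r\to0$. We can therefore fix two small congruent discs in the interior of $K$ such that, for all small $r$, we have $F<s'$ on one and $F>s'$ on the other.

Each of the parallel segments joining corresponding points of these discs contains a point $z_0$ with $F(z_0)=s'$. By Lemma 5(1) and (3), every $z\in B_r(z_0)$ is primed. By Fubini's theorem, the primed points have area at least $cr$, where $c>0$ does not depend on $r$. Thus
$$\int_K\mathbb E_zX_z\,dz\ge c\,rL^{-C}/2 .$$
This exceeds $b=r^2L^{2d}$ by a positive power of $1/r$. Proposition 9 now shows that $X_z=1$ for some $z$.

For this $z$, Lemma 7(1) shows that $D(x,\cdot)-D(x',\cdot)$ is constant on $B_{\rho/M}(z)$. The constant is at most $D(x,x')$ in absolute value. By (14), this disc covers a neighbourhood of $s$ for the centre $x$. ∎

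## 8. The proof of Theorem 1

We first remove the restriction $K,K'\subset B_{1/2}(0)$. Given any two disjoint closed discs, choose an integer $R$ such that both lie in $B_{R/2}(0)$, and apply the preceding sections to $h(R\,\cdot)-h_R(0)$. This change of coordinates multiplies $D$ and $\sigma$ by one constant, and multiplies $\mu$ and $w\,dz$ by another. Propositions 13 and 16 therefore hold for all such discs, with the same $\kappa_\alpha$.

Apply them to all disjoint pairs $K,K'$ with rational centres and radii. For each pair, take $f=\mathbf 1_K$ and a countable dense family of continuous $[0,1]$-valued functions supported in $K$. The case $f=\mathbf 1_K$ bounds the masses uniformly. So, on one event of probability one, Proposition 13 holds for every continuous $f$ supported in $K$.

Let $x_0\in\mathbb C$ and $s_0>0$. For $(x,s)$ close to $(x_0,s_0)$ and $\varepsilon$ small, the $\varepsilon$-neighbourhoods of $\mathcal S_s(x)$ lie in one compact set which does not contain $x_0$. Cover this set by the interiors of finitely many rational discs, all disjoint from a rational disc around $x_0$. A partition of unity then gives the convergence in (3). The limits $\ell^\alpha_{x,s}$ are finite measures on $\mathcal S_s(x)$, and they are weakly continuous in $(x,s)$. The last assertion of Proposition 13 gives (1) on $\mathbb C\setminus\{x\}$, which suffices because $\mu$ has no atoms.

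It remains to identify the support. Let $y\in\mathcal S_s(x)$. Every neighbourhood of $y$ contains points with $u<s$, namely points on a geodesic from $x$.

Suppose that $y\in\partial\{u\le s\}$. Then every neighbourhood of $y$ also contains points with $u>s$. By Proposition 16, every small rational disc around $y$ covers a neighbourhood of $s$. If $f\ge0$ is bounded and continuous, with $f(y)>0$, then the continuous density $t\mapsto\ell^\alpha_{x,t}(f)$ is bounded below near $s$. Thus $y$ lies in the support of $\ell^\alpha_{x,s}$.

Otherwise, $u\le s$ on a neighbourhood of $y$. The measures $\ell^\alpha_{x,t}$ with $t>s$ vanish there, and by continuity so does $\ell^\alpha_{x,s}$.

Finally, $\{u\le s\}$ is nonempty and compact, so its boundary is nonempty. This proves (2) and completes the proof. ∎
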